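\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dd}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{thm*}{Theorem}

\newcommand{\e}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\MCG}{\pi_0(Symp_c(M))}
\numberwithin{equation}{section}

\title{Dehn twists and distortion \\ in symplectic mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Dehn twist about a Lagrangian sphere in a Weinstein domain is undistorted in every finitely generated group of symplectic mapping classes containing it. This extends a theorem of Farb, Lubotzky and Minsky to all dimensions, with no condition on the first Chern class or on the homology class of the sphere. The free group generated by two twists is also undistorted when the spheres have Floer cohomology of rank at least three. Finally, no non-zero power of a twist lies in the image of a higher rank lattice. The proofs use a twisting number defined by the vanishing of Floer products.
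\end{abstract}

\tableofcontents

\section{Introduction}

A framed Lagrangian sphere $L$ in a symplectic manifold $M$ determines a Dehn twist $\tau_L$ in $\MCG$, the group of compactly supported symplectomorphisms up to isotopy. Twists are the main source of elements of this group, and one would like to know how far they behave like their two-dimensional namesakes. Smith's survey \cite{Smith} sets out the general comparison with mapping class groups of surfaces. We are concerned with its metric side: can a high power of a twist be written as a short word in other mapping classes?

The group $\MCG$ need not be finitely generated \cite{KS}, so the question is asked inside an arbitrary finitely generated subgroup $G$, with word length $|\cdot|$. An element $g\in G$ is \emph{undistorted} if $|g^k|$ grows linearly in $k$. For surfaces, the answer is known.

\begin{thm*}[Farb--Lubotzky--Minsky \cite{FLM}]
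The Dehn twist about an essential simple closed curve is undistorted in the mapping class group of a closed oriented surface.
\end{thm*}

Intersection numbers alone do not prove this. They grow linearly under $\tau^k$, but may grow exponentially with word length, so they only give $|\tau^k|\gtrsim\log k$. The proof in \cite{FLM} measures instead how many times one curve winds around an annulus relative to another. This twisting number obeys a triangle inequality, and each generator changes it by a bounded amount. It is defined using the cover of the surface associated to the curve, which has no counterpart for a simply connected sphere.

In higher dimensions, twists in Liouville manifolds have infinite order \cite{BGZ}. Keating \cite{Keating}, extending work of Ishida \cite{Ishida}, showed that two twists generate a free group if the spheres are not isomorphic in the Fukaya category and have Floer cohomology of rank at least two. Neither result gives a linear bound on word length. The distortion theorems of Polterovich \cite{Polterovich} and Gal--K\k{e}dra \cite{GK} use symplectic action, and concern diffeomorphisms rather than their isotopy classes. When $2c_1(M)=0$, a twist shifts the grading of its sphere \cite{Seidel00}, and one can study its powers by tracking degrees, as in \cite{FF}. We use no gradings. Our first result is:

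\begin{thm}\label{th:cyclic}
Let $M^{2n}$ be a Weinstein domain with $n\geq2$, and let $G\subset\MCG$ be a subgroup with a fixed finite generating set. There is a constant $C>0$ such that
\[
|\tau_L^k|\geq |k|/C
\]
for every Lagrangian sphere $L\subset M$ and every $k\in\Z$ with $\tau_L^k\in G$.
\end{thm}

The constant does not depend on $L$. The same method applies to the free subgroups of \cite{Keating}.

\begin{thm}\label{th:free}
Let $M$ and $G$ be as above. Suppose that $G$ contains $\tau_L$ and $\tau_{L'}$, where $\dim HF(L,L';\Z_2)\geq3$. Then the homomorphism from the free group of rank two to $G$ given by these twists is a quasi-isometric embedding.
\end{thm}

A classical use of such estimates is to rule out lattices. For surfaces, every homomorphism from a higher rank lattice to the mapping class group has finite image \cite{KM,FM}. We prove the part of that statement which concerns twists. It includes cocompact lattices, whose infinite cyclic subgroups are all undistorted.

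\begin{thm}\label{th:lattice}
Let $M$ be as above, and let $\Gamma$ be a lattice in a connected linear simple Lie group of real rank at least two. The image of a homomorphism $\Gamma\to\MCG$ contains no non-zero power of a Dehn twist.
\end{thm}

\begin{rmk}
On a surface, every mapping class of infinite order is undistorted \cite{FLM}; the proof uses the Nielsen--Thurston classification. We make no such claim in higher dimensions. We also leave open products of disjoint twists with mixed signs, and the case of Floer rank two in Theorem \ref{th:free}.
\end{rmk}

\section{Outline}

Section \ref{sec:prelim} lists the facts about Fukaya categories that we need. Write $hf$ for the dimension of Floer cohomology, and say that a sphere $X$ \emph{crosses} $L$ if $hf(L,X)\neq0$ and $X$ is not isomorphic to $L$. The argument has three ingredients.

\begin{itemize}
\item If $X$ crosses $L$, the $A_\infty$ action of the top class of $L$ on $HF(L,X)$ is trivial to all orders. Keating's formula for powers of a twist then determines $hf(Y,\tau_L^kX)$ up to an error independent of $k$ (section \ref{sec:ranks}).

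\item For $X$ and $Y$ crossing $L$, consider the integers $k$ for which every composite
\[
Y\longrightarrow L\longrightarrow\tau_L^{k-1}X
\]
vanishes. These sets behave like sets of pole orders at a point of an algebraic curve: they are compatible with addition, and they omit at most $hf(Y,X)$ positive integers. Their minima define a twisting distance $\delta_L(Y,X)$, which satisfies the triangle inequality and
\[
\delta_L(X,\tau_L^kX)\geq|k|,\qquad \delta_L(Y,X)\leq hf(Y,X)+1
\]
(section \ref{sec:twisting}). The second bound does not involve $L$.

\item After enlarging $M$, there is a finite collection of spheres, at least one of which crosses any given sphere of $M$. This comes from Seidel's double cover of a Lefschetz fibration (section \ref{sec:filling}).
\end{itemize}

The theorems are proved in section \ref{sec:conclusion}. There $\delta_L$ takes the place of the annular projections of \cite{FLM,MM}, and we adapt arguments familiar from surfaces. Section \ref{sec:examples} gives examples.

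\section{Spheres in the Fukaya category: preliminaries}\label{sec:prelim}

Let $N$ be a Liouville domain of dimension $2n\geq4$. A \emph{sphere} means a framed Lagrangian sphere in its interior. We use the Fukaya category of closed exact Lagrangians \cite{Seidel08}, over $\Z_2$ and without gradings, as in \cite{Keating}. Its twisted complexes form a triangulated category whose shift is the identity. The symbol $\cong$ denotes isomorphism in that category, and composition is written from right to left.

Exact compactly supported symplectomorphisms preserve Floer groups and their products. Their action on isomorphism classes of spheres depends only on their isotopy classes. We also use the following results.

\paragraph{Endomorphisms.} Fix a sphere $L$. The Fukaya category has a minimal, strictly unital model in which $hom(L,L)$ is the algebra $A=\Z_2[\e]/(\e^2)$, with no higher products \cite[Lemma 3.1 and Proposition 4.3]{Keating}. The only non-zero idempotent of $A$ is $1$. So if one sphere is a retract of another, the two are isomorphic.

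\paragraph{Duality.} For each sphere $X$ there is a linear form $\int_X:HF(X,X)\to\Z_2$ such that
\begin{equation}\label{eq:duality}
HF(Y,X)\otimes HF(X,Y)\to\Z_2,\qquad a\otimes b\mapsto\textstyle\int_X ab
\end{equation}
is a perfect pairing for all $Y$ \cite[Section 8c]{Seidel08}. In particular $hf$ is symmetric.

\paragraph{One twist.} There is an exact triangle
\begin{equation}\label{eq:triangle}
HF(L,X)\otimes L\xrightarrow{\ ev\ }X\longrightarrow\tau_LX\xrightarrow{\ \partial\ }HF(L,X)\otimes L
\end{equation}
(\cite{Seidel03} and \cite[Corollary 17.17]{Seidel08}). Hence the isomorphism class of $\tau_LX$ depends only on those of $L$ and $X$. If the sphere $X$ does not cross $L$, then $\tau_LX\cong X$.

\paragraph{Powers of a twist.} Work in the minimal model above, and let $k>0$. Keating \cite[Proposition 6.3 and Lemma 6.5]{Keating} shows that $HF(Y,\tau_L^kX)$ is the cohomology of a complex with subcomplex $HF(Y,X)$ and quotient
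\begin{equation}\label{eq:bar}
\bigoplus_{i=0}^{k-1}HF(L,X)\otimes(\Z_2\e)^{\otimes i}\otimes HF(Y,L).
\end{equation}
The differential on \eqref{eq:bar} is a sum of the operations $\mu^{j+1}(\,\cdot\,,\e,\ldots,\e)$ on the first factor and $\mu^{j+1}(\e,\ldots,\e,\,\cdot\,)$ on the last, for $j\geq1$.

\section{Floer ranks of iterated twists}\label{sec:ranks}

We first show that the differential on \eqref{eq:bar} vanishes for spheres. The case $j=1$ of the next statement is contained in \cite[Corollary 4.9]{Keating}.

\begin{prop}\label{th:vanishing}
Let $X\not\cong L$ be a sphere. For all $j\geq1$, $a\in HF(L,X)$ and $u\in HF(X,L)$,
\[
\mu^{j+1}(a,\e,\ldots,\e)=0\qquad\text{and}\qquad\mu^{j+1}(\e,\ldots,\e,u)=0.
\]
\end{prop}

\begin{proof}
Take the least $j$ for which one of these fails. Passing to the opposite category if necessary, assume that $b=\mu^{j+1}(a,\e,\ldots,\e)\neq0$. By duality, choose $u\in HF(X,L)$ with $\int_Lub=1$. Let $Q$ be the twisted complex
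\[
L\xrightarrow{\ \e\ }L\xrightarrow{\ \e\ }\cdots\xrightarrow{\ \e\ }L
\]
with $j$ terms. Define three morphisms, each with a single non-zero component:
\begin{itemize}
\item $\phi:Q\to X$ is $a$ on the last term;
\item $\psi:X\to Q$ is $u$ into the first term;
\item $e:L\to Q$ is $\e$ into the first term.
\end{itemize}
The first two are closed by minimality of $j$. The third is closed because all products of two or more copies of $\e$ vanish. Composition of twisted complexes gives $\phi e=b$.

For $z:L\to Q$, let $\lambda(z)$ be $\int_L$ of its component in the first term. No arrow of $Q$ ends there, and $\mu^1=0$, so $\lambda$ vanishes on coboundaries. We have
\begin{equation}\label{eq:lambda}
\lambda(\psi\phi e)=\lambda(\psi b)=\textstyle\int_Lub=1.
\end{equation}

The endomorphisms of $Q$ form the differential algebra of expressions $f+g\e$, where $f$ and $g$ are $j\times j$ matrices. The differential is $f+g\e\mapsto[J,f]\e$, where $J$ is a nilpotent Jordan block of size $j$. Its cohomology has dimension $2j$. Represent $\psi\phi$ by a cocycle $f+g\e$. Then $f$ commutes with $J$, so is a polynomial in $J$. By \eqref{eq:lambda}, its constant term is $1$. Thus $f+g\e$ is invertible, and $Q$ is a retract of $X$.

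It follows that $2j\leq hf(X,X)=2$. So $Q=L$ is a retract of $X$, which contradicts $X\not\cong L$.
\end{proof}

\begin{cor}\label{th:ranks}
Let $X$ and $Y$ be spheres, neither isomorphic to $L$. For all $k\in\Z$,
\begin{equation}\label{eq:ranks}
\Big|\,hf(Y,\tau_L^kX)-|k|\,hf(Y,L)\,hf(L,X)\,\Big|\leq hf(Y,X).
\end{equation}
\end{cor}

\begin{proof}
For $k>0$, the complex \eqref{eq:bar} has zero differential, and \eqref{eq:ranks} follows from the long exact sequence of a subcomplex. For $k<0$, use $hf(Y,\tau_L^kX)=hf(X,\tau_L^{-k}Y)$. The case $k=0$ is trivial.
\end{proof}

This has the same form as the inequality for curves used in \cite{Ishida}. The lower bound appears in \cite[Proposition 7.4]{Keating} with $\min(|k|,2)$ in place of $|k|$. For related work on spherical twists in graded categories, see \cite{Volkov,Kim}.

\section{Twisting numbers}\label{sec:twisting}

Fix a sphere $L$ and write $\tau=\tau_L$. In this section $X$, $Y$ and $Z$ are spheres crossing $L$. Since $\tau L=L$, their images under powers of $\tau$ cross $L$ as well.

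\subsection{Vanishing of products through $L$}

\begin{dd}
Write $Y\prec X$ if the product $HF(L,X)\otimes HF(Y,L)\to HF(Y,X)$ is zero. Set
\[
S(Y,X)=\{k\in\Z\ :\ Y\prec\tau^{k-1}X\}.
\]
\end{dd}

The relation $\prec$ is preserved when $\tau^{\pm1}$ is applied to both sides.

\begin{lem}\label{th:gaps}
At most $hf(Y,X)$ positive integers lie outside $S(Y,X)$.
\end{lem}

\begin{proof}
Put $p=hf(Y,L)\,hf(L,X)$, and let $r_k$ be the rank of the product through $L$ for the pair $(Y,\tau^{k-1}X)$. So $k\in S(Y,X)$ exactly when $r_k=0$. The triangle \eqref{eq:triangle} gives
\begin{equation}\label{eq:step}
hf(Y,\tau^kX)-hf(Y,\tau^{k-1}X)=p-2r_k.
\end{equation}
Sum over $1\leq k\leq m$ and apply Corollary \ref{th:ranks}:
\[
2\sum_{k=1}^m r_k=mp+hf(Y,X)-hf(Y,\tau^mX)\leq2\,hf(Y,X).\qedhere
\]
\end{proof}

\begin{lem}\label{th:factor}
Suppose that $Y\prec X$, and that $q:\tau X\to L$ is non-zero. Then every morphism $u:Y\to L$ factors through $q$.
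\end{lem}

\begin{proof}
To a linear form $\xi$ on $HF(L,X)$, associate the morphism $(\xi\otimes1)\partial:\tau X\to L$. If this morphism vanishes, then $\xi\otimes1=u'\circ ev$ for some $u':X\to L$, by \eqref{eq:triangle}. A class $v$ with $\xi(v)=1$ would satisfy $u'v=1_L$, making $L$ a retract of $X$. Hence $\xi=0$. The association is therefore injective, and it is bijective because $hf(\tau X,L)=hf(L,X)$.

Write $q=(\xi\otimes1)\partial$, and choose $v$ with $\xi(v)=1$. The morphism $v\otimes u:Y\to HF(L,X)\otimes L$ has composite $vu=0$ with $ev$. So it equals $\partial f$ for some $f:Y\to\tau X$, and $qf=u$.
\end{proof}

\begin{lem}\label{th:semigroup}
The following hold.
\begin{enumerate}
\item $S(Y,X)+S(X,Z)\subset S(Y,Z)$.
\item $S(X,X)$ contains every integer $k\geq4$, and no negative integer.
\item If $k\notin S(Y,X)$, then $9-k\in S(X,Y)$.
\end{enumerate}
\end{lem}

\begin{proof}
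(1) Let $a\in S(Y,X)$ and $b\in S(X,Z)$. By Lemma \ref{th:factor}, every morphism $Y\to L$ factors through $\tau^aX$. As $\tau^aX\prec\tau^{a+b-1}Z$, we get $Y\prec\tau^{a+b-1}Z$.

(2) By duality, some composite $X\to L\to X$ is non-zero, so $1\notin S(X,X)$. By Lemma \ref{th:gaps}, at most one other positive integer $k$ is missing. If $k\geq4$, then $2$ and $k-2$ are present, which contradicts (1). Finally, if $-j\in S(X,X)$ with $j\geq1$, then $1=3(-j)+(3j+1)$ would lie in $S(X,X)$.

(3) Replacing $X$ by $\tau^{k-1}X$, we may assume that $k=1$. So there are $u:Y\to L$ and $v:L\to X$ with $vu\neq0$. By duality there is an $f:X\to Y$ with $vuf\neq0$; in particular $uf\neq0$. By (2), $\tau^{-4}X\prec\tau^{-1}X$. Lemma \ref{th:factor} shows that every morphism $\tau^{-4}X\to L$ factors through $uf$, and hence through $Y$. By (2) again, $Y\prec\tau^3Y$. Therefore $\tau^{-4}X\prec\tau^3Y$, which says that $8\in S(X,Y)$.
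\end{proof}

\begin{rmk}
On an elliptic curve, take $L$ to be the skyscraper sheaf of a point and $X$ the structure sheaf. The same definition gives $S(X,X)=\{0,2,3,\ldots\}$, the Weierstrass semigroup of the point. Lemma \ref{th:gaps} corresponds to the Weierstrass gap theorem.
\end{rmk}

\subsection{The twisting distance}

Every set $S(Y,X)$ is non-empty by Lemma \ref{th:gaps}. It is bounded below, since $S(Y,X)+S(X,Y)$ contains no negative integer. Define
\[
d_L(Y,X)=\min S(Y,X),\qquad\delta_L(Y,X)=\max\{d_L(Y,X),\,d_L(X,Y)\}.
\]
These numbers depend only on the isomorphism classes of the three spheres. They are unchanged when a symplectomorphism is applied to all three. From the definition and Lemma \ref{th:semigroup},
\begin{gather}
d_L(Y,\tau^kX)=d_L(\tau^{-k}Y,X)=d_L(Y,X)-k,\qquad 0\leq d_L(X,X)\leq4,\label{eq:shift}\\
d_L(Y,Z)\leq d_L(Y,X)+d_L(X,Z),\qquad0\leq d_L(Y,X)+d_L(X,Y)\leq10.\label{eq:cocycle}
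\end{gather}
The last bound is Lemma \ref{th:semigroup}(3) with $k=d_L(Y,X)-1$. Note that $|d_L|\leq\delta_L$.

\begin{prop}\label{th:distance}
The function $\delta_L$ is symmetric and satisfies the triangle inequality. Moreover:
\begin{enumerate}
\item $\delta_L(X,\tau^kX)\geq|k|$.
\item $\delta_L(Y,X)\leq hf(Y,X)+1$.
\item If $\delta_L(Y,X)\geq15$, then $hf(Y,X)\geq2\,hf(Y,L)\,hf(L,X)$.
\end{enumerate}
\end{prop}

\begin{proof}
The triangle inequality follows from \eqref{eq:cocycle}, part (1) from \eqref{eq:shift}, and part (2) from Lemma \ref{th:gaps}. For (3), by \eqref{eq:cocycle} and symmetry we may assume that $d_L(Y,X)\leq-5$. By Lemma \ref{th:semigroup}, $S(Y,X)$ contains every integer $k\geq d_L(Y,X)+4$, so it contains $-1$ and $0$. Equation \eqref{eq:step} gives $hf(Y,X)=hf(Y,\tau^{-2}X)+2p$.
\end{proof}

Part (3) will serve as our version of Behrstock's inequality \cite{Behrstock}. We also need a one-sided estimate for twists about other spheres.

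\begin{lem}\label{th:orthogonal}
If $HF(L,L')=0$ and $k\geq0$, then $d_L(X,\tau_{L'}^kX)\leq4$.
\end{lem}

\begin{proof}
Since $\tau_{L'}L\cong L$, the sphere $\tau_{L'}^kX$ crosses $L$. Iterating \eqref{eq:triangle} gives a morphism $X\to\tau_{L'}^kX$ which induces an isomorphism on $HF(L,\cdot)$. So every morphism $L\to\tau_{L'}^kX$ factors through $X$. As $\tau^{-3}X\prec X$, it follows that $\tau^{-3}X\prec\tau_{L'}^kX$.
\end{proof}

\section{Filling collections of spheres}\label{sec:filling}

From now on $M$ is a Weinstein domain of dimension at least four.

\subsection{Enlarging $M$}

Giroux and Pardon \cite{GP} prove that $M$ is deformation equivalent to the total space $E$ of a Lefschetz fibration over a disc. The two completions are then exact symplectomorphic. Using the Liouville flow and rescaling the form on $M$, we embed $M$ exactly in the part of $E$ lying over a smaller disc, chosen to contain all the critical values.

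Seidel \cite[Section 18a]{Seidel08} considers the double cover of $E$ branched along a fibre outside this smaller disc. It contains two disjoint copies of $M$. A distinguished basis of thimbles ending on the branch fibre lifts to spheres $\Sigma_1,\ldots,\Sigma_m$. He shows that $\tau_{\Sigma_1}\cdots\tau_{\Sigma_m}$ carries a closed exact Lagrangian in one copy to its counterpart in the other, up to exact isotopy. This geometric statement does not involve gradings. Rounding corners, we obtain the following.

\begin{thm}[Giroux--Pardon, Seidel]\label{th:double}
After rescaling, $M$ embeds exactly in a Liouville domain $N$ containing spheres $\Sigma_1,\ldots,\Sigma_m$ with this property: for every sphere $X\subset M$, the sphere $\tau_{\Sigma_1}\cdots\tau_{\Sigma_m}X$ is isomorphic to a sphere $X'$ disjoint from $X$.
\end{thm}

All Floer groups will now be taken in $N$. For Lagrangians in $M$ they agree with those in $M$ \cite[Lemma 7.5]{Seidel08}. Since $H^1(M,\partial M;\R)=0$, compactly supported symplectomorphisms of $M$ extend by the identity to exact ones of $N$. In this way $\MCG$ acts on isomorphism classes of spheres in $N$.

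Write $\Sigma=\{\Sigma_1,\ldots,\Sigma_m\}$ and $\|X\|=\sum_a hf(\Sigma_a,X)$.

\begin{lem}\label{th:filling}
There is a constant $B$ such that the following hold.
\begin{enumerate}
\item Every sphere $X\subset M$ is crossed by a member of $\Sigma$.
\item $hf(Y,X)\leq B\,\|Y\|\,\|X\|$ for all spheres $X\subset M$ and $Y\subset N$.
\item For each $R$, the spheres $X\subset M$ with $\|X\|\leq R$ fall into finitely many isomorphism classes.
\end{enumerate}
\end{lem}

\begin{proof}
If no $\Sigma_a$ crosses $X$, then every $\tau_{\Sigma_a}$ fixes the isomorphism class of $X$. So $X'\cong X$, which is impossible since $HF(X,X')=0$. This proves (1).

Apply the $m$ twists to $X$ one at a time. By \eqref{eq:triangle}, twisting about $\Sigma_a$ multiplies $\|\cdot\|$ by at most $1+\|\Sigma_a\|$. Compose the middle maps of these $m$ triangles. We get a morphism $X\to X'$ whose cone is isomorphic to a twisted complex made of at most $B\|X\|$ members of $\Sigma$, counted with multiplicity, where $B$ depends only on $\Sigma$. The morphism is zero, so $X$ is a retract of that twisted complex. This gives (2).

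Over $\Z_2$ there are only finitely many twisted complexes of bounded size on $\Sigma$. Each has a finite endomorphism ring, and hence finitely many retracts up to isomorphism. This gives (3).
\end{proof}

\subsection{Twisting of mapping classes}

Let $V\subset M$ be a sphere and $g\in\MCG$. Applying Lemma \ref{th:filling}(1) to $g^{-1}V$, we see that some member of $g\Sigma$ crosses $V$. So we can define
\[
D_V(g,h)=\max\{\delta_V(Y,X)\ :\ Y\in g\Sigma\text{ and }X\in h\Sigma\text{ cross }V\}.
\]
This is symmetric, satisfies the triangle inequality, and obeys $D_{fV}(fg,fh)=D_V(g,h)$. Parts (1) and (2) of Proposition \ref{th:distance} give
\begin{equation}\label{eq:D}
D_V(1,\tau_V^k)\geq|k|,\qquad D_V(g,gs)\leq1+\max_{a,b}hf(\Sigma_a,s\Sigma_b).
\end{equation}

\begin{lem}\label{th:finite}
Let $K=16+\max_{a,b}hf(\Sigma_a,\Sigma_b)$. For fixed $g$ and $h$, only finitely many isomorphism classes of spheres $V\subset M$ satisfy $D_V(g,h)\geq K$.
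\end{lem}

\begin{proof}
We may assume that $g=1$. Choose $Y\in\Sigma$ and $X\in h\Sigma$ with $\delta_V(Y,X)\geq K$. If $\Sigma_a$ crosses $V$, then $\delta_V(\Sigma_a,X)\geq15$ by Proposition \ref{th:distance}(2). Part (3) of that proposition gives $hf(\Sigma_a,V)\leq hf(\Sigma_a,X)$. If $\Sigma_a$ does not cross $V$, then $hf(\Sigma_a,V)\leq2$. So $\|V\|$ is bounded in terms of $h$, and Lemma \ref{th:filling}(3) applies.
\end{proof}

\section{Conclusion of argument}\label{sec:conclusion}

We take all generating sets to be closed under inversion.

\subsection{Powers of one twist}

\begin{proof}[Proof of Theorem \ref{th:cyclic}]
Let $C=1+\max hf(\Sigma_a,s\Sigma_b)$, where $s$ runs over the generators and the identity. The first inequality of \eqref{eq:D} shows that $\tau_L$ has infinite order. For $k\neq0$, write $\tau_L^k=s_1\cdots s_\ell$ with $\ell=|\tau_L^k|\geq1$, and put $g_t=s_1\cdots s_t$. Then
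\[
|k|\leq D_L(1,\tau_L^k)\leq\sum_{t=1}^{\ell}D_L(g_{t-1},g_t)\leq C\ell.\qedhere
\]
\end{proof}

\subsection{Words in two twists}

We bound the number of syllables of a word by the growth of Floer ranks. We then show that different syllables use different parts of any path representing the word. That second step follows the usual argument for the lower bound in the Masur--Minsky distance formula; compare \cite{MM,ATW,CLM}.

\begin{proof}[Proof of Theorem \ref{th:free}]
Let $w=\tau_{L_1}^{a_1}\cdots\tau_{L_r}^{a_r}$, where all $a_i\neq0$ and $L_0,\ldots,L_{r+1}$ alternate between $L$ and $L'$. Put $\ell=|w|$. It suffices to bound $\sum|a_i|$ by a constant times $\ell+1$.

Let $w_i$ be the product of the first $i$ syllables. Set $V_0=L_0$, and $V_i=w_{i-1}L_i$ for $1\leq i\leq r+1$. Then
\[
V_{i+1}\cong\tau_{V_i}^{a_i}V_{i-1},\qquad hf(V_i,V_{i+1})=hf(L,L')\geq3.
\]

\emph{The number of syllables.} Fix $i$ and put $h_j=hf(V_i,V_j)$, so that $h_i=2$ and $h_{i+1}\geq3$. If $j>i$, $h_j\geq3$ and $h_j\geq h_{j-1}$, then $V_i\not\cong V_j$, and Corollary \ref{th:ranks} gives
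\[
h_{j+1}\geq3h_j-h_{j-1}\geq2h_j.
\]
The same induction applies for $j<i$. So $h_j$ increases strictly as $j$ moves away from $i$, and any two of the $V_j$ have Floer rank at least three. In particular, they cross.

Taking $i=0$ gives $hf(L_0,wL_{r+1})\geq2^r$. On the other hand, for a generator $s$ and a sphere $X\subset M$, Lemma \ref{th:filling}(2) gives
\[
\|sX\|=\sum_a hf(s^{-1}\Sigma_a,X)\leq\Big(B\sum_a\|s^{-1}\Sigma_a\|\Big)\|X\|.
\]
Using that lemma once more, $hf(L_0,wL_{r+1})$ is at most exponential in $\ell+1$. Hence
\begin{equation}\label{eq:syllables}
r\leq C_1(\ell+1)
\end{equation}
for a constant $C_1$ independent of $w$.

\emph{Active times.} If $j$ and $l$ lie on the same side of $i$, then
\begin{equation}\label{eq:sameside}
\delta_{V_i}(V_j,V_l)<15.
\end{equation}
For $j=l$ this follows from Proposition \ref{th:distance}(2). Otherwise, say $j$ is between $i$ and $l$. Then $hf(V_l,V_j)<hf(V_l,V_i)$, and \eqref{eq:sameside} follows from Proposition \ref{th:distance}(3).

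Let $1=g_0,\ldots,g_\ell=w$ be a shortest path in $G$. For $1\leq i\leq r$, call a time $t$ \emph{active for $i$} if every $Y\in g_t\Sigma$ crossing $V_i$ satisfies
\[
\delta_{V_i}(Y,V_{i-1})\geq30\qquad\text{and}\qquad\delta_{V_i}(Y,V_{i+1})\geq30.
\]
Suppose that $t$ is active for two different indices $i$ and $j$. Choose $Y\in g_t\Sigma$ crossing $V_i$. By \eqref{eq:sameside}, $\delta_{V_i}(Y,V_j)\geq15$, so
\[
hf(Y,V_j)\geq2\,hf(Y,V_i)\,hf(V_i,V_j)\geq6\,hf(Y,V_i).
\]
In particular $Y$ crosses $V_j$. Exchanging $i$ and $j$ gives $hf(Y,V_i)\geq6\,hf(Y,V_j)$, a contradiction. So each time is active for at most one index.

\emph{Counting.} Choose $c$ larger than all the numbers $hf(\Sigma_a,L)$, $hf(\Sigma_a,L')$ and $hf(\Sigma_a,s\Sigma_b)$, where $s$ is a generator or the identity. Fix $i$, choose $Y_t\in g_t\Sigma$ crossing $V_i$, and put
\[
f(t)=\delta_{V_i}(Y_t,V_{i-1}),\qquad\Delta=\delta_{V_i}(V_{i-1},V_{i+1})\geq|a_i|.
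\]
By Proposition \ref{th:distance}(2), consecutive values of $f$ differ by at most $c$. Comparing $Y_0$ with $V_0$ and $Y_\ell$ with $V_{r+1}$, and using \eqref{eq:sameside}, we get
\[
f(0)\leq c+15,\qquad f(\ell)\geq\Delta-c-15.
\]
Every $t$ with $30+c\leq f(t)\leq\Delta-30-c$ is active for $i$, by the triangle inequality. There are at least $(|a_i|-60-3c)/c$ such times. Summing over $i$ gives
\[
\sum_i|a_i|\leq c(\ell+1)+(60+3c)\,r.
\]
Together with \eqref{eq:syllables}, this proves the theorem.
\end{proof}

\subsection{Lattices}

We use four facts about a lattice $\Gamma$ as in Theorem \ref{th:lattice}. They also apply to its subgroups of finite index.
\begin{itemize}
\item $\Gamma$ is finitely generated, has finite centre, and each of its normal subgroups is finite or of finite index \cite{Margulis}.
\item A torsion-free subgroup of finite index is isomorphic to a finite index subgroup of $\mathbf H(\Z)\subset GL_d(\Z)$, for a semisimple group $\mathbf H$ over $\mathbb Q$ \cite{Margulis}.
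\item Unipotent elements $u$ of this subgroup satisfy $|u^j|=O(\log j)$ \cite{LMR}.
\item In an isometric action of $\Gamma$ on a Gromov hyperbolic geodesic space, no element has positive stable translation length \cite{Haettel}.
\end{itemize}
We will contradict the last of these, by means of the following construction.

\begin{thm*}[Bestvina--Bromberg--Fujiwara {\cite[Theorems A and B]{BBF}}]
Let $\{\mathcal C_i\}$ be uniformly hyperbolic connected graphs, with non-empty subsets $\pi_i(j)\subset\mathcal C_i$ for $j\neq i$. Put $\rho_i(j,l)=\mathrm{diam}(\pi_i(j)\cup\pi_i(l))$. Suppose that, for some $\theta$:
\begin{enumerate}
\item[(P0)] each $\pi_i(j)$ has diameter at most $\theta$;
\item[(P1)] for distinct $i,j,l$, the numbers $\rho_i(j,l)$ and $\rho_j(i,l)$ do not both exceed $\theta$;
\item[(P2)] for fixed $j,l$, only finitely many $i$ have $\rho_i(j,l)>\theta$.
\end{enumerate}
Then the $\mathcal C_i$ embed isometrically in a hyperbolic geodesic space, equivariantly for any group that permutes them by isometries and respects the subsets $\pi_i(j)$.
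\end{thm*}

To apply this we need a family of spheres that cross one another. Translates of a sphere may well be disjoint, so the first task is to sort them into suitable finite sets.

\begin{proof}[Proof of Theorem \ref{th:lattice}]
Suppose that $\gamma\in\Gamma$ maps to $\tau_L^k$ with $k>0$. Passing to a subgroup of finite index and a power of $\gamma$, assume that $\Gamma$ is torsion-free and of finite index in $\mathbf H(\Z)$. A rational unipotent element of $\mathbf H$ has a power in $\Gamma$. So after taking a further power, both factors of the Jordan decomposition $\gamma=\sigma u$ lie in $\Gamma$. Here $\sigma$ is semisimple and $u$ is unipotent.

We omit the homomorphism from the notation, and regard spheres up to isomorphism. By \eqref{eq:D}, $\gamma$ acts with infinite order on the set of spheres of $N$. The kernel of the action of $\Gamma$ therefore has infinite index, and so is trivial.

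\emph{Step 1: a congruence subgroup.} Suppose that $gL$ does not cross $L$. Then $\tau_L$ fixes $gL$, so the actions of $\tau_L$ and $\tau_{gL}$ on spheres commute. Hence $g\gamma g^{-1}$ commutes with $\gamma$, and $g\sigma g^{-1}$ commutes with $\sigma$. The integer matrix $g\sigma g^{-1}\sigma^{-1}$ is then semisimple, and its eigenvalues are ratios of eigenvalues of $\sigma$. Only finitely many characteristic polynomials arise in this way.

Choose an integer $q$ such that, among these polynomials, only $(x-1)^d$ is congruent to $(x-1)^d$ modulo $q$. Let $\Gamma'\subset\Gamma$ be the congruence subgroup of level $q$, and let $Z$ be the centraliser of $\sigma$ in $\Gamma'$. If the element $g$ above lies in $\Gamma'$, then $g\sigma g^{-1}\sigma^{-1}$ is both semisimple and unipotent, so it is trivial. We have shown that
\begin{equation}\label{eq:cosets}
gL\text{ crosses }L\text{ for every }g\in\Gamma'\setminus Z.
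\end{equation}

\emph{Step 2: the orbit $P=Z\cdot L$ is finite.} For $h\in\Gamma$, let $F(h)$ be the set of spheres $V\subset M$ with $D_V(1,h)\geq K$. It is finite by Lemma \ref{th:finite}. Fix an integer $b$ with $kb>K$.

Let $V=zL$ with $z\in Z$. Then $\gamma_V=z\gamma z^{-1}$ maps to $\tau_V^k$. It equals $\sigma u_V$, where $u_V=zuz^{-1}$ is unipotent and commutes with $\sigma$. Since $\sigma$ commutes with $\gamma_V$, the image of $\gamma_V$ is also the $k$-th power of the twist about $\sigma^iV$, for every $i$. By \eqref{eq:D}, the orbit $\langle\sigma\rangle V$ lies in $F(\gamma_V^b)$, so it is finite.

Next, \eqref{eq:D} and the triangle inequality give
\[
kbj\leq D_V(1,\sigma^{bj}u_V^{bj})\leq\sum_{i=0}^{j-1}D_{\sigma^{-bi}V}(1,\sigma^b)+O(\log j),
\]
where the last term comes from the word length of $u_V^{bj}$. As $kb>K$, some term of the sum is at least $K$ once $j$ is large. So $\langle\sigma\rangle V$ meets $F(\sigma^b)$, a finite set which does not depend on $V$. Thus $P$ lies in a finite union of finite orbits.

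Let $\beta$ be a positive power of $\gamma$ lying in $Z$, say with image $\tau_L^{k'}$. It permutes the finite set $P$. By Proposition \ref{th:distance}(1), no member of $P$ crosses $L$. Since $Z$ is transitive on $P$, distinct members of $P$ have zero Floer cohomology. Also $Z\neq\Gamma'$. Otherwise a subgroup of finite index would fix $L$, and a power of $\gamma$ would be central in it.

\emph{Step 3: a line for each coset.} Consider the sets $gP$, indexed by $\Gamma'/Z$. By \eqref{eq:cosets}, spheres belonging to different sets cross. Let $\nu$ be the size of $P$. For spheres $X,Y$ crossing every member of $P$, put
\[
e(Y,X)=\sum_{V\in P}d_V(Y,X).
\]
Such spheres exist because $Z\neq\Gamma'$, and $e$ is $Z$-invariant. Fix one of them, $X_0$, and set $x(X)=e(X_0,X)$. By \eqref{eq:cocycle},
\begin{equation}\label{eq:line}
\big|x(X)-x(Y)-e(Y,X)\big|\leq10\nu.
\end{equation}
For $j\geq0$, equation \eqref{eq:shift} and Lemma \ref{th:orthogonal} give $x(\beta^jX_0)\leq4\nu-k'j$. Invariance and \eqref{eq:cocycle} then give $x(\beta^{-j}X_0)\geq k'j-4\nu$. By \eqref{eq:line}, consecutive terms of the sequence $x(\beta^jX_0)$, $j\in\Z$, differ by a bounded amount. So this sequence is coarsely dense in $\R$.

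Define a graph $\mathcal C_P$ whose vertices are the spheres crossing every member of $P$, joining $X$ to $Y$ when $|e(X,Y)|$ and $|e(Y,X)|$ are at most $R$. For large $R$, the preceding estimates show that $\mathcal C_P$ is connected and that $x:\mathcal C_P\to\R$ is a quasi-isometry. The group $Z$ acts on $\mathcal C_P$, and $\beta$ has positive stable translation length. Define $\mathcal C_{gP}$ by translation.

\emph{Step 4: the axioms.} For different translates $P_1,P_2$ of $P$, let $\pi_{P_1}(P_2)$ be $P_2$ itself, viewed as a set of vertices of $\mathcal C_{P_1}$. The distance between two vertices $W,X$ of this graph is bounded above by a fixed affine function of $\max_{V\in P_1}\delta_V(W,X)$. For $W,W'\in P_2$ we have $hf(W,W')\leq2$, so $\delta_V(W,W')\leq3$. This gives (P0).

If $\rho_{P_1}(P_2,P_3)$ is large enough, there is therefore a $V\in P_1$ such that $\delta_V(W,X)\geq15$ for all $W\in P_2$ and $X\in P_3$. By Proposition \ref{th:distance}(3), $hf(W,X)>hf(V,X)$ for all such $W$ and $X$. If $\rho_{P_2}(P_1,P_3)$ were also that large, some $W\in P_2$ would satisfy the reverse inequality for every $V\in P_1$. This gives (P1).

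Finally, Proposition \ref{th:distance}(2) gives
\[
\delta_V(gL,g'L)\leq D_V(g,g')+2\|L\|+2
\]
whenever $gL$ and $g'L$ cross $V$. So for a suitable $\theta$ independent of $g$ and $g'$, the inequality $\rho_{P_1}(gP,g'P)>\theta$ forces $D_V(g,g')\geq K$ for some $V\in P_1$. By Lemma \ref{th:finite}, there are finitely many such $V$, and each lies in at most one translate of $P$. This gives (P2).

Thus $\Gamma'$ acts on a hyperbolic geodesic space in which $\mathcal C_P$ embeds isometrically. The element $\beta$ has positive stable translation length there, which contradicts Haettel's theorem.
\end{proof}

\section{Examples: Milnor fibres and forbidden relations}\label{sec:examples}

The hypothesis of Theorem \ref{th:free} can be met as soon as two spheres cross.

\begin{cor}
Suppose that $M$ contains spheres $L$ and $L''$ which cross, and put $L'=\tau_{L''}^5L$. Then $\tau_L$ and $\tau_{L'}$ generate a free group of rank two which is undistorted in every finitely generated subgroup of $\MCG$ containing it.
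\end{cor}

\begin{proof}
Corollary \ref{th:ranks} gives $hf(L,L')\geq5\,hf(L,L'')^2-2\geq3$.
\end{proof}

This applies to the Milnor fibre of any degenerate isolated hypersurface singularity, in complex dimension at least two. Such a fibre contains a rescaled copy of the $(A_2)$ Milnor fibre \cite[Section 9]{Keating}, and so contains two spheres meeting transversely in one point.

Theorem \ref{th:cyclic} also excludes certain relations between a twist and arbitrary mapping classes.

\begin{cor}
Let $L\subset M$ be a sphere and $k\neq0$. Then $\tau_L^k$ is not the commutator of two elements of $\MCG$ which commute with it.
\end{cor}

\begin{proof}
If $[g,h]=\tau_L^k$ commutes with $g$ and $h$, then $\tau_L^{kj^2}=[g^j,h^j]$. This element has length at most $4j$ in the group generated by $g$ and $h$, which contradicts Theorem \ref{th:cyclic}.
\end{proof}

Homology does not detect this obstruction. For odd $n$, a twist acts on middle homology by a symplectic transvection, and in $Sp_{2g}(\Z)$ with $g\geq2$ every transvection has a non-zero power which is a commutator of just this kind.

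\end{document}
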